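# Quantized Geodesic Lengths and Volumes of Hyperbolic Handlebodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum Teichmüller theory of Chekhov–Fock and Kashaev is expected to compute hyperbolic volumes in its classical limit. The triangulations of 3-manifolds that it produces come from sequences of flips and need not be geometric, and this is the main obstacle to a proof. We remove the obstacle for bordered surfaces of any genus with an odd number of marked points on each boundary circle. Take two weighted ideal triangulations that satisfy Rivin's inequalities. We show that the trace of the product of the exponentials of their quantized lengths is finite and is asymptotic to a positive constant times $\exp(-\mathrm{Vol}/\pi\hbar)$. Here $\mathrm{Vol}$ is the volume of the convex ideal polyhedral handlebody whose exterior dihedral angles are the weights. The key step is an exact formula for the Fock–Goncharov intertwiner as a state integral over the Delaunay triangulation of this handlebody.

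## 1 Introduction

### 1.1 The volume problem

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. Let $\mathcal P\subset\partial\Sigma$ be a finite set with an odd number of points on each boundary circle. We exclude the monogon and the triangle. This class contains the minimal-marked bordered surfaces of [Kim], in every genus. Write $\mathcal B$ for the set of boundary arcs. We identify an ideal triangulation with its set $\Delta$ of interior arcs, and put $|\Delta|=2d$.

Quantization [CF, Ka, FG] assigns to each interior ideal arc $e$ a self-adjoint operator $\mathbf l_e$, its *quantized geodesic length*. Kim [Kim] studies quantized lengths with a view to the modular functor conjecture, which describes the operators attached to disjoint curves; see [SS, BGKRX] for recent progress. A principal reason for wanting such a functor is the three-dimensional theory that it should define. That theory concerns curves that cross. The relative position of their length operators is expected to encode the volume of a hyperbolic 3-manifold [TY, AK, CEZ].

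Here is a precise form of the question. Let $\Delta,\Delta'$ be ideal triangulations with positive weights $\theta_e$ on their arcs. Put
$$
\mathbf l_\mu=\sum_{e\in\Delta}\theta_e\mathbf l_e,\qquad
\mathbf l_\nu=\sum_{e\in\Delta'}\theta_e\mathbf l_e,\qquad
h=2\pi\hbar,\qquad \kappa=\frac{1+\hbar}{2\pi\hbar},
$$
and
$$
Z^\hbar(\theta)=\operatorname{Tr}\bigl(e^{-\kappa\mathbf l_\mu}e^{-\kappa\mathbf l_\nu}\bigr)\in[0,\infty].
$$
For bounded positive operators, $\operatorname{Tr}(XY)$ means $\|X^{1/2}Y^{1/2}\|_{\rm HS}^2$. The number $Z^\hbar$ is the supremum of $\operatorname{Tr}(f(\mathbf l_\mu)g(\mathbf l_\nu))$ over compactly supported $f,g$ with $0\le f(t),g(t)\le e^{-\kappa t}$.

Lengths generate earthquakes, and an earthquake in imaginary time is a bending. So $Z^\hbar$ should be governed by a hyperbolic manifold bent along $\Delta$ on one side and along $\Delta'$ on the other.

### 1.2 An approach through Delaunay triangulations

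A sequence of flips from $\Delta$ to $\Delta'$ writes $Z^\hbar$ as an integral with one factor for each tetrahedron of a *layered* triangulation. When such a triangulation is geometric, the volume appears at a saddle point. This happens for punctured tori [Gu], and the saddle point was found in [TY]. In higher complexity even the preferred layered triangulations of mapping tori are generically not geometric [FTW].

Rigorous asymptotics are known for the Andersen–Kashaev invariant under geometricity hypotheses [BGP, BW]. They are also known for the Kashaev–Luo–Vartanov integral [KLV] on geometric triangulations of cusped manifolds [W], and for the Turaev–Viro type invariants of [LMSWY1, LMSWY2]. These results start from a state integral attached to a suitable triangulation. For us the operators are given in advance, and the problem is to show that a geometric triangulation computes them.

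We do this by deforming the hyperbolic structure. Near the Fuchsian locus we find a Delaunay triangulation that is layered. We then prove that the state integral of the Delaunay triangulation does not change under deformation.

Several ingredients are borrowed.

- Our tetrahedral weight is a Fourier transform of the one in [KLV].
- The use of regular triangulations to compare subdivisions of a canonical decomposition comes from [GHRS].
- The construction near the Fuchsian locus is in the spirit of [Bo, Gu, DMS].
- The final Laplace analysis follows the pattern of the works cited above.

### 1.3 Summary of results

Let $H$ be the handlebody obtained from $\Sigma\times[-1,1]$ by collapsing the intervals over $\partial\Sigma$. Its boundary is triangulated by $\Delta$ on top, $\Delta'$ on the bottom, and $\mathcal B$ on the equator. A *circuit* is a simple closed path in the dual graph of the lifted triangulation of $\partial\widetilde H$, where $\widetilde H$ is the universal cover. It is *elementary* if it is the link of a vertex. Let $\mathscr A$ be the set of functions $\theta\colon\Delta\sqcup\Delta'\sqcup\mathcal B\to(0,\pi)$ such that

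- **(A1)** the weights crossed by each elementary circuit sum to $2\pi$;
- **(A2)** the weights crossed by each other circuit sum to more than $2\pi$.

By (A1) and the parity assumption, the weights on $\mathcal B$ are determined by the others. Thus $\mathscr A$ is a convex open subset of $\mathbb R^{\Delta\sqcup\Delta'}$.

Let $\mathscr M$ be the set of marked, complete, finite volume hyperbolic structures on $H\setminus\mathcal P$ whose boundary triangles are totally geodesic ideal triangles, with exterior dihedral angles in $(0,\pi)$.

**Proposition 1.1** (dihedral angles; Theorem 3.5). *The exterior dihedral angles give a homeomorphism $\mathscr M\to\mathscr A$.*

For the disc this is due to Rivin [R2]. Schlenker [Sch] proved the analogous statement for manifolds with incompressible boundary, which excludes handlebodies, so we include a proof. Write $M_\theta$ for the structure with angles $\theta$.

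The Fock–Goncharov intertwiner $\mathbf K_{\Delta,\Delta'}\colon L^2(\mathbb R^\Delta)\to L^2(\mathbb R^{\Delta'})$ is recalled in Section 2.2. Our first main theorem is exact in $\hbar$.

**Theorem 1.2** (state integral formula; Theorem 4.3). *Let $M\in\mathscr M$ and $\hbar>0$. The integral kernel of $\mathbf K_{\Delta,\Delta'}$ is a smooth function. It equals the absolutely convergent state integral of the Delaunay triangulation of $M$.*

Our second main theorem solves the volume problem in this setting.

**Theorem 1.3** (volume theorem; Theorem 5.1). *Let $\theta\in\mathscr A$. Then $Z^\hbar(\theta)<\infty$ for all $\hbar>0$, and there is a constant $\tau(\theta)>0$ such that*
$$
Z^\hbar(\theta)\sim\tau(\theta)\,\exp\Bigl(-\frac{\operatorname{Vol}(M_\theta)}{\pi\hbar}\Bigr)\qquad(\hbar\to0).
$$

No hypothesis is made on a sequence of flips, and the angles need not be small. Section 6.1 shows that the theorem applies to $\Delta'=\varphi^n(\Delta)$ for every pseudo-Anosov class $\varphi$ of a one-holed surface and all large $n$. Our results concern lengths of arcs. We do not prove the analogous statement for closed loops; see Section 6.2.

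## 2 Quantization of bordered surfaces

### 2.1 Lengths of arcs and their quantization

On a hyperbolic surface with a horocycle at each marked point, let $l_e$ be the signed length of the arc $e$ between horocycles. Changing the horocycles adds $t_p+t_{p'}$ to the length of an arc with ends $p,p'$. We call this a *gauge* change. By the parity assumption there is a unique gauge in which $l=0$ on $\mathcal B$. In this gauge $(l_e)_{e\in\Delta}$ are global coordinates on Teichmüller space [Pe].

The shear coordinates are $x_e=\frac12\sum_f\varepsilon_{ef}l_f$, where $\varepsilon$ is the exchange matrix. This matrix is invertible [FST, Theorem 14.3], and the Poisson bracket is $\{l_e,x_f\}=2\delta_{ef}$.

For a flip $e\to e'$, put $A=l_e+l_{e'}$. Let $B,C$ be the sums of the lengths of the two pairs of opposite sides of the quadrilateral, named so that $x:=x_e=(B-C)/2$. The Ptolemy relation is $e^{A/2}=e^{B/2}+e^{C/2}$.

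Faddeev's quantum dilogarithm is
$$
\Phi(z)=\exp\Bigl(-\frac14\int_{\mathbb R+i0}\frac{e^{-ipz}}{\sinh(\pi p)\sinh(\pi\hbar p)}\frac{dp}{p}\Bigr).
$$
We use the following standard facts [FKV, AK, BGP].

- **(Φ1)** $\Phi$ is holomorphic and nonzero for $|\operatorname{Im}z|<\pi(1+\hbar)$, and $\overline{\Phi(\bar z)}=1/\Phi(z)$. On closed substrips, $\log|\Phi(y+i\eta)|=\eta\max(y,0)/h+O(1)$, and the derivatives of $\log\Phi$ grow at most linearly.
- **(Φ2)** Put $L(z)=-\mathrm{Li}_2(-e^z)$. For $|\operatorname{Im}z|<\pi$ we have $\log\Phi(z)=L(z)/(ih)+O(\hbar)$, locally uniformly. For real parts the estimate is uniform on closed substrips.
- **(Φ3)** Let $\alpha_A,\alpha_B,\alpha_C$ have positive real parts and sum $\pi$, with $\alpha_A$ real, and put $u=i(1+\hbar)(\pi-\alpha_A)$. Ramanujan's integral reads
$$
\int_{\mathbb R}\frac{\Phi(x-u)}{\Phi(x+u)}e^{2\kappa\alpha_Bx}\,dx=2\pi\sqrt\hbar\;S(\alpha_A)S(\alpha_B)S(\alpha_C),
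$$
where $S(\alpha)=e^{iz^2/8\pi\hbar}\Phi(z)/\Phi(0)$ at $z=i(1+\hbar)(2\alpha-\pi)$.

**Proposition 2.1** ([CF, Ka, FG]). *There are self-adjoint operators $\mathbf l_e$ on one Hilbert space, one for each interior arc, with the following properties. For each $\Delta$, the $\mathbf l_e$ with $e\in\Delta$ form an irreducible Weyl system with $[\mathbf l_e,\mathbf x_f]=2ih\,\delta_{ef}$. For each flip,*
$$
\mathbf l_{e'}=\Phi(\mathbf x_e)\,(\mathbf C-\mathbf l_e)\,\Phi(\mathbf x_e)^{-1}.
$$
*Here $\mathbf x_e$ and $\mathbf C$ are the same linear combinations of lengths as in the classical case.*

### 2.2 The intertwiner on Weyl symbols

Let $\mathrm{Op}_\Delta$ be Weyl quantization, $e^{i\xi\cdot l}\mapsto e^{i\xi\cdot\mathbf l}$. It identifies $L^2(\mathbb R^\Delta)$ with the Hilbert–Schmidt operators, and
$$
\operatorname{Tr}\bigl(\mathrm{Op}_\Delta(f)\,\mathrm{Op}_\Delta(g)\bigr)=c_0\hbar^{-d}\int fg\,dl,
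$$
where $c_0>0$ depends only on the marked surface. Define $\mathbf K_{\Delta,\Delta'}=\mathrm{Op}_{\Delta'}^{-1}\circ\mathrm{Op}_\Delta$. This is the intertwiner of [FG] on the symplectic double.

Left and right multiplication by $\mathbf x_e$ act on symbols as $x+u$ and $x-u$, where $u=-ih\,\partial/\partial l_e$. Hence the intertwiner $\mathbf K_e$ of one flip acts on the variable $l_e$ alone. It is the Fourier multiplier
$$
m(u)=\Phi(x-u)/\Phi(x+u),
$$
followed by the substitution $l_e=C-l_{e'}$. Its kernel is
$$
K=\frac1{2\pi h}\int_{\mathbb R+i\eta}m(u)\,e^{-iu(A-C)/h}\,du,\qquad 0<\eta<\pi(1+\hbar).\tag{2.1}
$$
This depends only on $A-C$ and $B-C$. So it is gauge invariant, and it makes sense for arbitrary side lengths. We record three properties.

- **(K1)** $\mathbf K_e$ is a real unitary involution that preserves Schwartz functions.
- **(K2)** $K$ is polynomially bounded. Thus on Schwartz functions $\mathbf K_e$ is given by an absolutely convergent integral.
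- **(K3)** On a polygon with arbitrary fixed side lengths, a product of flip operators depends only on the first and last triangulations.

For (K1), note that $|m(u)|=1$ and $m(-u)=\overline{m(u)}$ on $\mathbb R$, and use (Φ1). For (K2), take $\eta=1/(1+|A-C|)$ in (2.1) and use (Φ1). For (K3), the relations among flips are generated by involutions, commuting squares and pentagons. The first two kinds are immediate. The side lengths of a pentagon can be gauged to zero, and then the relation follows from Proposition 2.1.

### 2.3 The tetrahedral weight

Give lengths to the six edges of a tetrahedron, and let $A,B,C$ be the sums over the three pairs of opposite edges. A *shape* is a triple $\alpha=(\alpha_A,\alpha_B,\alpha_C)$ of positive numbers with sum $\pi$. Put
$$
G=e^{-\pi\kappa A}K,\qquad G_\alpha=e^{\kappa\,\alpha\cdot l}\,G,\qquad \alpha\cdot l=\alpha_AA+\alpha_BB+\alpha_CC.
$$
The function $G_\alpha$ is gauge invariant, so it is a function on a plane.

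**Lemma 2.2.** *Each $G_\alpha$ is a Schwartz function on this plane, and $G$ is symmetric in $A,B,C$.*

*Proof.* Put $\beta=\pi-\alpha_A$ and take $\eta=(1+\hbar)\beta$ in (2.1). Then
$$
|G_\alpha|\le\frac1{2\pi h}\int g(x-t)g(x+t)\,dt\le\frac{\|g\|_2^2}{2\pi h},\qquad g(y)=\frac{e^{\kappa\alpha_By}}{|\Phi(y+i\eta)|}.\tag{2.2}
$$
By (Φ1), $g$ decays exponentially at both ends. So $G_\alpha$ is bounded for every shape. Varying the shape shows that it decays exponentially. The same argument applies to derivatives, which only introduce polynomial factors.

Now fix $C=0$ and integrate $G_\alpha$ first in $A$ and then in $B$. The first integral is Fourier inversion in (2.1), and the second is (Φ3). The result is $4\pi\sqrt\hbar\,S(\alpha_A)S(\alpha_B)S(\alpha_C)$. By analytic continuation this gives the two-sided Laplace transform of $G$, which is therefore symmetric. ∎

### 2.4 State integrals

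Let $T$ be a finite 3-dimensional triangulation with nonempty boundary, in which any two tetrahedra are joined by a chain of shared triangles. Call $T$ *angled* if its tetrahedra can be given shapes $\alpha_\sigma$ with angle sum $2\pi$ at each interior edge. Its *state integral* is the following function of the boundary lengths:
$$
\Psi_T=\prod_{e\subset\partial T}e^{\pi\kappa l_e}\int\prod_{\sigma\in T}G(l_\sigma)\prod_{e\text{ interior}}e^{2\pi\kappa l_e}\,dl_e .
$$
It does not involve the shapes. If $\theta_e$ is $\pi$ minus the angle sum at the boundary edge $e$, then
$$
e^{-\kappa\,\theta\cdot l}\,\Psi_T=\int\prod_\sigma G_{\alpha_\sigma}(l_\sigma)\prod_{e\text{ interior}}dl_e.\tag{2.3}
$$

Suppose that lengths restrict to a pure gauge on each tetrahedron. The three lengths of a triangle determine the gauge parameters at its vertices, so these parameters propagate across triangles. With Lemma 2.2 this has two consequences.

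- If the lengths of one triangle are held fixed, the integrand of (2.3) is a Schwartz function of the other lengths. In particular $\Psi_T$ converges absolutely.
- If the vertex links are connected, the integrand is a Schwartz function modulo gauge.

For triangulations of $H$ we always put $l=0$ on $\mathcal B$. This fixes the gauge, so the integrand is then Schwartz in all remaining variables.

**Lemma 2.3.**

1. *Let $T$ be the layered triangulation of $H$ given by a sequence of flips from $\Delta$ to $\Delta'$, where these have no common arc. If $T$ is angled, then $\Psi_T$ is the kernel of $\mathbf K_{\Delta,\Delta'}$.*
2. *Two angled triangulations related by a 2–3 move have the same state integral.*
3. *Let $T^+$ be angled, and obtained from $T$ by attaching a tetrahedron that flips a boundary edge $e$ to $e'$. Fix all other boundary lengths. If $\Psi_T$ is Schwartz in $l_e$, or $\Psi_{T^+}$ is Schwartz in $l_{e'}$, then both are, and $\Psi_{T^+}=\mathbf K_e\Psi_T$.*

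*Proof.* (1) Each interior edge is created once and removed once. So the integrand of $\Psi_T$ is the product of the kernels $K$. Test it against compactly supported smooth functions. By (K1) and (K2) the iterated integral computes $\mathbf K_{\Delta,\Delta'}$, and by (2.3) Fubini's theorem applies.

(2) Apply (1) to the two flip sequences, of lengths two and three, that make up the pentagon relation. Both give angled triangulations of a bipyramid, so their state integrals agree. By gauge covariance this holds for all nine boundary lengths, and by Lemma 2.2 it holds for every labelling. Now use Fubini's theorem.

(3) Write $f(y)=\Psi_T$ and $g(y')=\Psi_{T^+}$, where $y=l_e$ and $y'=l_{e'}$. By definition $g=\int Kf\,dy$. If $f$ is Schwartz, we conclude by (K2).

Suppose instead that $g$ is Schwartz. Let $\pi-\beta$ be the angle of the new tetrahedron at $e$, and put $\eta=(1+\hbar)\beta$. By (2.3), the functions $fe^{\kappa\beta y}$ and $ge^{-\kappa\beta y'}$ are Schwartz. Hence
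$$
J(u)=\frac{e^{-iuC/h}}{m(u)}\int g(y')\,e^{iuy'/h}\,dy'
$$
is holomorphic for $0<\operatorname{Im}u<\eta$, continuous up to the boundary, and of at most exponential growth. On the upper line it equals $\int f(y)e^{-iuy/h}dy$, by the convolution theorem. On the real line it is the same transform of $\mathbf K_e^{-1}g$. Pair $J$ with the Fourier transform of a Gaussian and shift the contour. This shows that $f$ and $\mathbf K_e^{-1}g$ have the same integral against every Gaussian, so they are equal. ∎

## 3 Ideal polyhedral handlebodies

Let $M\in\mathscr M$ and $\Gamma=\pi_1(H)$. The universal cover $\widetilde M\subset\mathbb H^3$ is the convex hull of its ideal vertices. Open each edge of $\partial\widetilde H$ into a lune. The outward normal rays then define the *Gauss map*, a homeomorphism from $\partial\widetilde H$ onto the ordinary set of $\Gamma$. In particular $\Gamma$ acts as a Schottky group, possibly of rank $0$ or $1$.

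The structure $M$ is determined by the complex shear coordinates of its top boundary. We give $\mathscr M$ the resulting topology from $\mathbb C^\Delta$.

### 3.1 Delaunay triangulations

Represent the ideal vertices by a $\Gamma$-invariant set $\mathcal V$ of future light-like vectors in $\mathbb R^{3,1}$, in the gauge where the equator edges have length zero. The vertices lie in the ordinary set. So for fixed $v\in\mathcal V$, the ping-pong description of a Schottky group gives
$$
|\langle v,w\rangle|\ge c\|w\|\quad(w\ne v),\qquad \|w\|\to\infty\ \text{ as $w$ leaves finite subsets of }\mathcal V,\tag{3.1}
$$
locally uniformly on $\mathscr M$.

Let $\Xi$ be the set of linear forms $\xi$ with $\xi\ge1$ on $\mathcal V$. It is nonempty by (3.1). Following [EP], a *Delaunay cell* is the convex hull of a contact set $\{v\in\mathcal V:\xi(v)=1\}$ that spans $\mathbb R^{3,1}$.

**Lemma 3.1.**

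1. *The Delaunay cells are finite ideal polyhedra that tile $\widetilde M$ face to face. Modulo $\Gamma$, their vertex sets belong to a finite list, locally uniformly on $\mathscr M$.*
2. *If $M'$ is close enough to $M$, every cell of $M'$ has its vertices in one cell of $M$.*

*Proof.* (1) Fix a sequence of flips from $\Delta$ to $\Delta'$. Its straightened tetrahedra form a locally finite chain in $\widetilde M$ with boundary $\partial\widetilde M$, so they cover $\widetilde M$. Thus each vector $p$ in the cone over $\widetilde M$ is a nonnegative combination $\sum t_iv_i$ of the vertices of one of them. These tetrahedra form finitely many orbits, so for $\xi\in\Xi$,
$$
\xi(p)\ge\sum t_i\ge c\,|\langle p,p\rangle|^{1/2}.
$$
Taking $p=\xi(w)v+\xi(v)w$ gives
$$
\xi(v)\,\xi(w)\ge\tfrac12c^2\,|\langle v,w\rangle|\qquad(v,w\in\mathcal V).
$$
By (3.1), the contact sets belong to a finite list modulo $\Gamma$, and $\Xi$ is locally defined by finitely many inequalities. For $p$ in the interior of the cone, $\xi(p)$ attains its minimum at a vertex of $\Xi$. By linear programming duality, $p$ lies in the cone spanned by the corresponding contact set. So the cells form the normal fan of $\Xi$, and they tile.

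(2) By (1) it suffices to treat a sequence $M_k\to M$ having cells with a fixed vertex set $W$. Let $\xi_k$ be the corresponding forms. If they are bounded, a limit lies in $\Xi$ and equals $1$ on $W$, so $W$ lies in a cell of $M$. Otherwise a limit of $\xi_k/\|\xi_k\|$ defines a support plane of $\widetilde M$ through at least four vertices. This is impossible, because the faces of $\widetilde M$ are triangles. ∎

The free group $\Gamma$ is left orderable and acts freely on $\mathcal V$. So we may fix a $\Gamma$-invariant total order on $\mathcal V$. Subdivide each cell by *pulling*: cone its first vertex over the faces that do not contain it, these faces being subdivided in the same way. The subdivisions agree on common faces. We call the result the *Delaunay triangulation* $T(M)$. It is geometric, and hence angled.

Recall that a triangulation of a finite set of vectors is *regular*, with heights $a(v)$, if its simplices are the contact sets of the linear forms $\xi\ge a$. For a finite set $V\subset\mathcal V$, give the $j$-th element the height $1+\delta^j$, with $\delta>0$ small. Every tetrahedron of $T(M)$ with vertices in $V$ belongs to the regular triangulation with these *pulling heights*.

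### 3.2 Deformations of the dihedral angles

Let $V(\alpha)$ be the volume of the ideal tetrahedron of shape $\alpha$. A decorated ideal tetrahedron has the shape $\alpha(l)$ of the Euclidean triangle with sides $e^{A/2},e^{B/2},e^{C/2}$. The function $V$ has negative definite Hessian, and the Schläfli formula gives
$$
U(l):=\max_\alpha\bigl(2V(\alpha)+\alpha\cdot l\bigr)=2V(\alpha(l))+\alpha(l)\cdot l .\tag{3.2}
$$
Thus $U$ has gradient $\alpha(l)$, and its Hessian is positive definite modulo gauge [R1, LY].

**Lemma 3.2.** *The angle map takes $\mathscr M$ into $\mathscr A$ and is a local diffeomorphism.*

*Proof.* Vertex links are Euclidean polygons, which gives (A1). A non-elementary circuit is represented by a closed geodesic of the hyperbolic surface $\partial\widetilde M$ that crosses the same edges. This is a closed polygon in $\mathbb H^3$, so its total curvature exceeds $2\pi$. At each edge it turns by at most the exterior dihedral angle. This gives (A2).

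Consider $\sum_\sigma U(l_\sigma)$ as a function of the lengths of the non-equator edges of $T(M)$. Its Hessian is positive definite, and its gradient is the vector of angle sums. So the angle sums are local coordinates. The locus where all interior sums equal $2\pi$ is a neighbourhood of $M$ in $\mathscr M$. ∎

**Lemma 3.3.** *The angle map $\mathscr M\to\mathscr A$ is proper.*

*Proof.* Let the angles of $M_k$ converge to $\theta\in\mathscr A$. We first bound the shears of $\partial M_k$.

Choose horospheres so that at each vertex the longest horocyclic corner arc has length $1$. Each corner then carries a band of horocyclic arcs, of some width $w\ge0$, between the horosphere and the arc of length $1$. Each vertex has a corner of width zero. The bands join up to form a measured foliation of part of $\partial M_k$. It suffices to bound the widths.

Suppose they are unbounded. Fix $n$ with $(n-1)\min\theta>2\pi+1$, and fix a large $D$. Among starting points on the edges, those whose leaf contains an arc longer than $e^{-D}$ within $n$ steps have measure $O(nD)$. So for large $k$ some leaf of $\partial\widetilde M_k$ crosses edges $e_0,\dots,e_n$ along arcs of length at most $e^{-D}$. Near the leaf, these edges are $O(ne^{-D})$-close to each other in position and in direction.

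Cut $\widetilde M_k$ by the plane orthogonal to $e_0$ at the leaf. We obtain a small convex polygonal path whose turning angles are the dihedral angles up to $O(ne^{-D})$. By the choice of $n$ the path closes up. It therefore gives a circuit of length at most $n$ whose angle sum is $2\pi+O(n^2e^{-D})$. There are finitely many such circuits modulo $\Gamma$, so for large $D$ and $k$ it is elementary, by (A2). The leaf then passes through a corner of width zero, a contradiction.

After passing to a subsequence, the pleated surfaces $\partial\widetilde M_k$ and the holonomies converge. The limit has angles in $(0,\pi)$, so its Gauss map is a local homeomorphism. It is a limit of injective maps, hence injective. The images of lifted meridians are disjoint Jordan curves paired by generators of $\Gamma$. So the limit holonomy is a Schottky group whose ordinary set is the image of the Gauss map. Each face plane still supports all the vertices. Therefore the limit surface is the whole boundary of their convex hull, and the limit belongs to $\mathscr M$. ∎

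### 3.3 A layered Delaunay triangulation

**Proposition 3.4.** *If $\mathscr A\ne\varnothing$, then $\Delta$ and $\Delta'$ have no common arc, and there is $M\in\mathscr M$ such that $T(M)$ is layered.*

*Proof.* **Step 1: a direction of bending.** Fix $\theta\in\mathscr A$. We claim that $\ell=\sum_{e\in\Delta\sqcup\Delta'}\theta_el_e$ is proper and bounded below on Teichmüller space.

Replace the Ptolemy relation by $A=\max(B,C)$. This changes $\ell$ by a bounded amount and makes it piecewise linear on rational cones. So it suffices to prove that the new function is positive at nonzero rational points.

Scale such a point and add a large constant to all lengths, including those of $\mathcal B$. The lengths become the intersection numbers $i(c,e)$ of a normal multicurve $c$, made of loops and of arcs ending on $\mathcal B$. By (A1), the value of the function is
$$
\sum_{e\in\Delta\sqcup\Delta'}\theta_e\,i(c,e)-\sum_{b\in\mathcal B}(\pi-\theta_b)\,i(c,b).
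$$
Each loop contributes a positive amount. Each arc contributes the angle sum of the circuit obtained by doubling it, minus $2\pi$. This is positive unless the arc encircles a marked point. If all components encircle marked points, the original point is a pure gauge, and hence zero. The claim follows.

Let $X$ be a minimum of $\ell$. At $X$, the Hamiltonian vectors of the two halves of $\ell$ are opposite. Since $\{l_e,x_f\}=2\delta_{ef}$, we obtain a tangent vector $w$ with
$$
dx_e(w)>0\quad(e\in\Delta),\qquad dx_e(w)<0\quad(e\in\Delta'),\tag{3.3}
$$
where each shear is taken in its own triangulation. These conditions are open, so we may perturb $(X,w)$.

**Step 2: a sequence of flips.** Give $\Delta$ the complex shears $x_e+is\,dx_e(w)$, with $s$ small. The vertex vectors in $\mathbb R^{2,1}\oplus\mathbb R$ become
$$
\bigl(v+O(s^2),\ s\zeta(v)+O(s^2)\bigr).
$$
For $g\in\Gamma$, the function $\zeta\circ g-\zeta$ is the restriction of a linear form.

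Let $e=v_1v_3$ be the diagonal of a quadrilateral $v_1v_2v_3v_4$ in any triangulation. Write $c_1v_1+c_3v_3=c_2v_2+c_4v_4$ with all $c_i>0$, and put
$$
E_e(f)=c_1f(v_1)+c_3f(v_3)-c_2f(v_2)-c_4f(v_4).
$$
The piecewise linear interpolant of $f$ is strictly concave across $e$ exactly when $E_e(f)>0$. With a suitable orientation of the last coordinate, $E_e(\zeta)$ is a positive multiple of $dx_e(w)$. The number $E_e(1)$ is a positive multiple of Penner's simplicial coordinate [Pe], which is not identically zero in $X$.

Choose $(X,w)$ generic. Then in every triangulation the affine functions $t\mapsto E_e(1+t\zeta)$ are nonconstant and have distinct zeros.

By (3.3), the interpolant $\zeta_\Delta$ is strictly concave across its edges, and $\zeta_{\Delta'}$ is strictly convex across its edges. Their difference is nonnegative, concave and not zero, so it is positive in the interior. Hence there is no common arc.

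The interpolant of $1+t\zeta$ is concave on $\Delta$ for $t\gg0$, and on $\Delta'$ for $t\ll0$. Decrease $t$ from $+\infty$, and flip an edge whenever its $E_e(1+t\zeta)$ vanishes. This keeps the interpolant $f_t$ concave.

Only finitely many arcs can occur. Indeed, let $vv'$ be an edge at a time $t\ge0$, and put $p=v+v'$. A concave interpolant dominates every other interpolant, so
$$
2+t\bigl(\zeta(v)+\zeta(v')\bigr)=f_t(p)\ge 1_\Delta(p)+t\zeta_\Delta(p)\ge c\,|\langle p,p\rangle|^{1/2}+t\bigl(\zeta(v)+\zeta(v')\bigr).
$$
This bounds the length of $vv'$. For $t\le0$, use $\Delta'$ instead. Each triangulation is concave on an interval of times, so none recurs. The process thus has finitely many flips, at times $t_1>\dots>t_n$. It ends at $\Delta'$, by uniqueness of the concave interpolant.

**Step 3: the structure.** Realize the resulting layered triangulation with the deformed vertices, for small $s>0$. In each tetrahedron the old diagonal lies above the new one, because $E_e(\zeta)>0$. So the tetrahedra are nondegenerate and coherently oriented, with shapes near $(\pi,0,0)$.

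The angle sum at an interior edge is close to $2\pi$ and is a multiple of $2\pi$, so it equals $2\pi$. The exterior angles on $\Delta\sqcup\Delta'$ are small and positive by (3.3). Those on $\mathcal B$ are slightly less than $\pi$. We have constructed a point $M\in\mathscr M$.

Divide the last coordinate by $s$. As $s\to0$, the linear form equal to $1$ on the $j$-th tetrahedron tends to $(v,\zeta)\mapsto\lambda_j(v)-t_j\zeta$. Here $\lambda_j$ is the linear piece of $f_{t_j}$ on the flipped quadrilateral. By strict concavity, this limit exceeds $1$ at every other vertex. So for small $s$, the piecewise linear function equal to $1$ at the vertices is strictly concave across each interior triangle. It is then concave on the cone over $\widetilde M$, and the tetrahedra are the Delaunay cells. ∎

### 3.4 Parametrization by dihedral angles

**Theorem 3.5** (dihedral angles; Proposition 1.1). *The angle map $\mathscr M\to\mathscr A$ is a homeomorphism. In particular $\mathscr M$ is connected.*

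*Proof.* By Lemmas 3.2 and 3.3 the map is a covering of a convex set. It is onto by Proposition 3.4.

For injectivity we use the following theorem [BO, Théorème 3]. A non-Fuchsian geometrically finite metric whose bending lamination is a given weighted multicurve is unique up to isotopy. Compressible boundary is allowed.

Suppose $M_1\ne M_2$ have the same angles. Allow the vertices to leave the sphere at infinity in the projective model. This adds $|\mathcal P|$ parameters. Push one vertex outward by $\epsilon$. The angle sum there exceeds $2\pi$ by the area of the truncation polygon, which is of exact order $\epsilon$, and the other vertex sums do not change. With Lemma 3.2, this shows that the map to all dihedral angles is a local diffeomorphism at $M_1$ and at $M_2$.

So there are distinct structures $M_1',M_2'$ with equal angles and with all vertices hyperideal. Truncate them and double them along the truncation polygons. We obtain two convex cores with the same bending multicurve, namely the doubled edges. By [BO] their holonomies are conjugate. The conjugating isometry matches the axes of the doubled edges, and hence the vertices. Thus $M_1'=M_2'$, a contradiction. ∎

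## 4 State integral formula for the intertwiner

The Delaunay triangulation jumps at degenerate cells, and new tetrahedra can appear in the faces of those cells. We now show that the state integral does not jump.

### 4.1 Triangulations of a perturbed polyhedron

Let $Q$ be a convex ideal polyhedron, viewed in the projective model. Call a simplex on its vertex set *facial* if its vertices lie in one face of $Q$. Let $R$ be a regular triangulation of a small perturbation of this vertex set. Let $R^\circ$ be the set of its non-facial tetrahedra.

**Lemma 4.1.** *If the perturbation is small enough, the following hold.*

1. *A nonempty subset of $R^\circ$ that is closed under crossing non-facial triangles equals $R^\circ$.*
2. *The facial triangles of $R^\circ$ form a triangulation of each face of $Q$.*
3. *$R$ is obtained from $R^\circ$ by attaching the facial tetrahedra one at a time, each as a flip in one face.*

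*Proof.* The barycentre of a non-facial simplex lies in a fixed compact convex subset of the interior of $Q$. Facial simplices miss this subset. Joining two tetrahedra of $R^\circ$ by a generic segment in it proves (1).

Let $F$ be a face, and let $p\in F$ lie on no edge or diagonal. Consider a short segment through $p$ transverse to $F$. The only triangles of $R$ that it meets have all their vertices in $F$. A non-facial tetrahedron on such a triangle has its fourth vertex off $F$, so it contains the inner end of the segment.

Going outward, the segment therefore meets exactly one non-facial tetrahedron, and afterwards only facial ones. This proves (2).

The concave function that defines $R$ has a constant outward derivative on each tetrahedron. This derivative strictly decreases each time the segment crosses a triangle. Attach the facial tetrahedra in decreasing order of this derivative. Each then has both inner triangles on the current boundary, which proves (3). ∎

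### 4.2 Invariance under deformation

**Proposition 4.2.** *The function $M\mapsto\Psi_{T(M)}$ is locally constant on $\mathscr M$.*

*Proof.* Put $T=T(M)$. By Lemma 3.1 it suffices to consider a sequence $M_k\to M$ with $T(M_k)=T'$ constant. Every tetrahedron of $T'$ then has its vertices in a Delaunay cell of $M$. Fix a large $k$.

**Step 1: the amplitude of a cell.** Let $Q$ be a cell of $M$, and let $T_Q$ be its pulling triangulation. Let $\vartheta$ denote the exterior angles of $Q$. They vanish on the diagonals of faces. By (2.3), $e^{-\kappa\vartheta\cdot l}\Psi_{T_Q}$ is Schwartz modulo gauge.

For any choice $\rho$ of triangulations of the faces of $Q$, let $\psi_{Q,\rho}$ be obtained from $\Psi_{T_Q}$ by flip operators in the faces. By (K3), it does not depend on the flips chosen. The flip operators are gauge invariant and commute with the factor $e^{-\kappa\vartheta\cdot l}$. So by (K1), $e^{-\kappa\vartheta\cdot l}\psi_{Q,\rho}$ is again Schwartz modulo gauge. In particular $\psi_{Q,\rho}$ is Schwartz in any one or two diagonal lengths when the other lengths are fixed.

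**Step 2: the part of $T'$ in a cell.** Let $T'_Q$ be the set of non-facial tetrahedra of $T'$ with vertices in $Q$. It is nonempty for large $k$, since it must cover a given interior point of $Q$. It is closed under crossing non-facial triangles, since such a triangle lies in no other cell of $M$.

Take the vertices of $Q$ at their positions in $M_k$, and move them slightly along the sphere into general position. This configuration has two regular triangulations of interest.

- $R_0$ uses pulling heights chosen for $M$, and it contains $T_Q$.
- $R$ uses pulling heights chosen for $M_k$, and it contains all tetrahedra of $T'$ with vertices in $Q$.

Both containments hold because they are given by strict inequalities. By Lemma 4.1(1), $R_0^\circ=T_Q$ and $R^\circ=T'_Q$.

Any two regular triangulations of a configuration are connected by bistellar moves through regular triangulations [GKZ, Chapter 7]. Our points are in convex and general position, so these are 2–3 moves between geometric triangulations. Lemma 2.3(2) gives $\Psi_{R}=\Psi_{R_0}$.

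Now pass from $T_Q$ to $R_0$ by attaching facial tetrahedra. Then pass from $R$ to $T'_Q$ by removing facial tetrahedra. By Lemmas 4.1(3) and 2.3(3), each step applies a flip operator. Hence
$$
\Psi_{T'_Q}=\psi_{Q,\rho},\tag{4.1}
$$
where $\rho$ is the boundary triangulation of $T'_Q$.

**Step 3: gluing.** Let $F$ be a face shared by cells $Q$ and $Q^*$. Apply the transverse segment argument of Lemma 4.1 to $T'$. A segment through a generic point of $F$ meets one tetrahedron of $T'_Q$, then some tetrahedra with all vertices in $F$, and then one tetrahedron of $T'_{Q^*}$. The middle tetrahedra belong to $R$, so they can be ordered as before. They form a sequence of flips between the two triangulations of $F$.

For each orbit of faces, attach this sequence to one of the two sides. By Lemma 2.3(3), formula (4.1) persists for the enlarged pieces. These pieces glue to $T'$ along matching face triangulations $\rho$. Fubini's theorem gives $\Psi_{T'}=I(\rho)$, where
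$$
I(\rho)=\int\prod_Q\psi_{Q,\rho}\;\prod_e e^{n_e\pi\kappa l_e}\;dl .
$$
The first product runs over the cells modulo $\Gamma$. The second runs over the edges of the cell decomposition, and the integers $n_e$ do not depend on $\rho$. The integration is over the interior edges and the face diagonals. In the same way $\Psi_T=I(\rho_0)$, where $\rho_0$ consists of the pulling triangulations of the faces.

By Step 1 and the propagation of gauge parameters across triangles, $I(\rho)$ converges absolutely for every matching choice $\rho$. Change $\rho$ by one flip. The flipped length occurs in exactly two slots of the integrand, one for each side of the face. The same operator $\mathbf K_e$ is applied in both slots, by the symmetry in Lemma 2.2. It is real and unitary, so for a Schwartz function $f$ of two variables,
$$
\int\bigl((\mathbf K_e\otimes\mathbf K_e)f\bigr)(y,y)\,dy=\int f(y,y)\,dy .
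$$
Thus $I(\rho)$ is unchanged. Flips connect $\rho$ to $\rho_0$, so $\Psi_{T'}=\Psi_T$. ∎

### 4.3 The first main theorem

**Theorem 4.3** (state integral formula; Theorem 1.2). *For every $M\in\mathscr M$ and $\hbar>0$, the kernel of $\mathbf K_{\Delta,\Delta'}$ is $\Psi_{T(M)}$. If $M=M_\theta$, then $e^{-\kappa\theta\cdot l}\Psi_{T(M)}$ is a Schwartz function on $\mathbb R^{\Delta\sqcup\Delta'}$.*

*Proof.* The first assertion holds at the point found in Proposition 3.4, by Lemma 2.3(1). It extends to all of $\mathscr M$ by Proposition 4.2 and Theorem 3.5. The second assertion follows from (2.3). ∎

## 5 On the classical limit

### 5.1 The second main theorem

**Theorem 5.1** (volume theorem; Theorem 1.3). *Let $\theta\in\mathscr A$. Let $\Psi$ be the kernel of $\mathbf K_{\Delta,\Delta'}$, and let $l^0$ be the edge lengths of $M_\theta$.*

1. *For all $\hbar>0$,*
$$
Z^\hbar(\theta)=c_0\hbar^{-d}\int e^{-\kappa\theta\cdot l}\,\Psi\,dl<\infty .
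$$
2. *There are constants $\tau,\tau'>0$ such that, as $\hbar\to0$,*
$$
Z^\hbar(\theta)\sim\tau\,e^{-2\operatorname{Vol}(M_\theta)/h},\qquad
\Psi(l^0)\sim\tau'\,\hbar^{-d}\,e^{-(2\operatorname{Vol}(M_\theta)-\theta\cdot l^0)/h}.
$$

### 5.2 The trace formula

Let $l_\mu,l_\nu$ be the linear symbols of $\mathbf l_\mu,\mathbf l_\nu$. Let $f=\phi^2$ and $g=\chi^2$ with real $\phi,\chi\in C_c^\infty(\mathbb R)$. We claim that
$$
\operatorname{Tr}\bigl(f(\mathbf l_\mu)\,g(\mathbf l_\nu)\bigr)=c_0\hbar^{-d}\int f(l_\mu)\,g(l_\nu)\,\Psi\,dl.\tag{5.1}
$$

Choose canonical operators $(\mathbf q,\mathbf p)$ for $\Delta$ with $\mathbf q_1=\mathbf l_\mu$. As $\epsilon\downarrow0$, the trace class operators
$$
\phi(\mathbf q_1)\,e^{-\epsilon(\mathbf p^2+\mathbf q^2)}\,\phi(\mathbf q_1)
$$
increase to $f(\mathbf l_\mu)$. The Weyl symbol of each is a Gaussian convolved in $p_1$ with the Wigner function of $\phi$. So these symbols are Schwartz and uniformly bounded. They are supported in a fixed slab $|l_\mu|\le r$, and they converge pointwise to $f(l_\mu)$.

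Approximate $g(\mathbf l_\nu)$ in the same way. By Theorem 4.3, $\Psi$ is integrable on the product of the two slabs, and the analogue of (5.1) holds for the approximating operators. Monotone convergence on the left and dominated convergence on the right give (5.1).

Now let $f$ and $g$ increase to $e^{-\kappa t}$. This proves Theorem 5.1(1).

### 5.3 Asymptotics of one tetrahedron

**Lemma 5.2.** *Let $l^0$ be the lengths of a nondegenerate decorated ideal tetrahedron, and put $\alpha^0=\alpha(l^0)$. Let $r$ be the distance from $l$ to $l^0$ modulo gauge. For small $\hbar$ and all $l$,*
$$
|G_{\alpha^0}(l)|\le C\hbar^{-1/2}\exp\Bigl(-\frac{2V(\alpha^0)+c\min(r,r^2)}h\Bigr).\tag{5.2}
$$
*Uniformly for $l$ near $l^0$, with a continuous function $k>0$,*
$$
G_{\alpha^0}(l)\sim\hbar^{-1/2}\,k(l)\exp\Bigl(-\frac{U(l)-\alpha^0\cdot l}h\Bigr).\tag{5.3}
$$

*Proof.* Let $\alpha$ be a shape and $\beta=\pi-\alpha_A$. The function
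$$
y\mapsto\operatorname{Im}L(y+i\beta)-\alpha_By
$$
has derivative $\arg(1+e^{y+i\beta})-\alpha_B$. It is strictly convex and grows linearly at both ends. Its minimum is $V(\alpha)$, by the Bloch–Wigner formula for the volume.

Apply this in (2.2), using (Φ2). There $\beta$ and $\alpha_B$ are multiplied by $1+\hbar$, which changes the minimum by $O(\hbar)$. We obtain
$$
|G_\alpha|\le C\hbar^{-1/2}e^{-2V(\alpha)/h},
$$
uniformly for $\alpha$ near $\alpha^0$.

We have $G_{\alpha^0}=G_\alpha\,e^{-\kappa(\alpha-\alpha^0)\cdot l}$. Choose $\alpha-\alpha^0$ in the direction of $l-l^0$, of size $\delta\min(1,r)$, with $\delta$ small and fixed. The function $2V(\alpha)+\alpha\cdot l^0$ is stationary at $\alpha^0$, so (5.2) follows.

For (5.3), put $\alpha=\alpha(l)$ and use the contour $u=t+i\beta$ in (2.1). By (Φ2), the integrand is $\exp(W(u)/h)$ to leading order, where
$$
W(u)=i\bigl(L(x+u)-L(x-u)-u(A-C)\bigr).
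$$
The law of cosines reads $A-C=2\log|1+e^{x+i\beta}|$. Hence $W'(i\beta)=0$.

By the convexity noted above, $\operatorname{Re}W$ has its unique maximum on the contour at $t=0$, and it decreases linearly at infinity. The second derivative $W''(i\beta)=-2\operatorname{Im}L''(x+i\beta)$ is real and negative. The exact integrand is positive at $t=0$.

Laplace's method gives $K\sim\hbar^{-1/2}k_0(l)\,e^{W(i\beta)/h}$ with $k_0>0$. Since $\arg(1+e^{x+i\beta})=\alpha_B$, we have
$$
W(i\beta)=\beta(A-C)-2\alpha_Bx-2V(\alpha)=\pi A-U(l).
$$
Multiply by $e^{\kappa(\alpha^0\cdot l-\pi A)}$, and absorb the constant difference $\kappa-1/h$ into $k$. This proves (5.3). ∎

### 5.4 Proof of Theorem 5.1(2)

Let $T=T(M_\theta)$ have $n$ tetrahedra, with shapes $\alpha^0_\sigma$. Then $T$ has $n+2d$ edges off the equator. This is clear for a layered triangulation, and the number of edges minus the number of tetrahedra is fixed by the Euler characteristic. By Theorem 4.3, part (1) and (2.3),
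$$
Z^\hbar(\theta)=c_0\hbar^{-d}\int_{\mathbb R^{n+2d}}\prod_\sigma G_{\alpha^0_\sigma}(l_\sigma)\,dl .
$$

Consider the function $\sum_\sigma\bigl(U(l_\sigma)-\alpha_\sigma^0\cdot l_\sigma\bigr)$. By (3.2), it has a nondegenerate minimum at the edge lengths $l^0$ of $T$, with value $2\operatorname{Vol}(M_\theta)$.

Substitute $l=l^0+\sqrt\hbar\,y$, and multiply the integrand by $\hbar^{n/2}e^{2\operatorname{Vol}(M_\theta)/h}$. By (5.3) it converges pointwise to a positive Gaussian. By (5.2) it is dominated by an integrable function. The powers of $\hbar$ cancel:
$$
\hbar^{-d}\cdot\hbar^{-n/2}\cdot\hbar^{(n+2d)/2}=1 .
$$
This proves the first asymptotic formula.

For the second, fix the boundary lengths at $l^0$ and integrate over the $n-2d$ interior edges only. The same argument gives the power $\hbar^{-n/2}\hbar^{(n-2d)/2}=\hbar^{-d}$. ∎

## 6 Consequences and future

### 6.1 Spectral projections and mapping classes

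The volume can also be read from the spectral projections $E_\mu,E_\nu$ of the two length operators. Let $\ell_\mu,\ell_\nu$ be the weighted lengths of $\Delta,\Delta'$ in the three-dimensional metric of $M_\theta$.

**Corollary 6.1** (overlaps of length eigenstates). *Let $I_\epsilon,J_\epsilon$ be the intervals of radius $\epsilon$ about $\ell_\mu,\ell_\nu$. Then*
$$
\lim_{\epsilon\to0}\ \limsup_{\hbar\to0}\ \Bigl|\,h\log\operatorname{Tr}\bigl(E_\mu(I_\epsilon)E_\nu(J_\epsilon)\bigr)+2\operatorname{Vol}(M_\theta)-\ell_\mu-\ell_\nu\Bigr|=0 .
$$

*Proof.* By monotonicity, the trace is at most $e^{\kappa(\ell_\mu+\ell_\nu+2\epsilon)}Z^\hbar$. For a lower bound, apply (5.1) to $e^{-\kappa t}$ multiplied by cutoffs supported in the two intervals and equal to $1$ near their centres. By Section 5.4 the result is asymptotic to $Z^\hbar$. So the trace is at least $(1-o(1))\,e^{\kappa(\ell_\mu+\ell_\nu-2\epsilon)}Z^\hbar$. ∎

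**Corollary 6.2** (pseudo-Anosov classes). *Let $\Sigma$ have one boundary circle and one marked point. Let $\varphi$ be pseudo-Anosov, and put $\Delta'=\varphi^n(\Delta)$. For all large $n$, Theorem 5.1 applies with the same weight $s$ on every interior arc, for any $0<s<\pi/(8d)$.*

*Proof.* The equator has weight $\pi-4ds>\pi/2$. So (A2) holds for circuits that cross it at least four times.

Every other circuit is a doubled arc, and (A2) asks that this arc cross $\Delta\sqcup\Delta'$ more than $8d$ times. An arc parallel to the boundary that passes the marked point $j$ times has $8dj$ crossings, and it is elementary when $j=1$. Only finitely many other arcs cross $\Delta$ at most $8d$ times. For each of them, the number of crossings with $\varphi^n(\Delta)$ tends to infinity. ∎

### 6.2 Future topics

**Closed loops.** Replace the weighted arcs by two weighted multicurves that fill a punctured surface, and use the loop operators of [Kim]. We expect the same trace to decay at the rate of the volume of the convex core with these bending laminations. Our proof does not give this. Delaunay cells along a closed bending line can have infinitely many vertices, and our estimates are not uniform when arcs spiral towards a loop.

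**The leading constant.** The constant $\tau(\theta)$ is an explicit Gaussian integral over the edges of $T(M_\theta)$. In view of [W, LMSWY1], it should be expressible through an adjoint Reidemeister torsion of the double of $M_\theta$.
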